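\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\NN{\mathbb{N}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\e{\varepsilon}
\def\tx{\tilde{x}}
\def\tmu{\tilde{\mu}}
\def\Leb{{\rm Leb}}

\begin{document}
\title{Dimension and absolute continuity of SRB measures\\ for surface maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Kaplan--Yorke conjecture for SRB measures of smooth, possibly non-invertible, maps of closed surfaces. For a generic $C^\infty$ map, and for every member of a generic finite-dimensional family, each ergodic SRB measure has Hausdorff dimension equal to its Lyapunov dimension. It is absolutely continuous when the sum of its exponents is positive. No uniform hyperbolicity is assumed, and critical points are allowed. The same conclusions hold for every real-analytic non-special Anosov map on the two-torus. These results come from a dichotomy valid for all smooth maps: an SRB measure is absolutely continuous unless its unstable curves are, to infinite order, almost surely independent of the negative orbit.
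\end{abstract}

\section{Introduction}

Let $M$ be a closed Riemannian surface, $f:M\to M$ a $C^\infty$ map and $\mu$ an ergodic invariant probability measure with finite Lyapunov exponents $\lambda_1\geq\lambda_2$. We call $\mu$ an \textit{SRB measure} if $\lambda_1>0$ and its conditional measures on unstable manifolds are absolutely continuous (see Subsection \ref{subsec srb}). Thus ergodicity and finiteness of the exponents are part of the definition in this paper. The \textit{Hausdorff dimension} and the \textit{Lyapunov dimension} of such a measure are
$$
\dim_H\mu=\inf\big\{\dim_HZ\;\big|\;\mu(Z)=1\big\},\qquad
\dim_L\mu=\begin{cases}1+\lambda_1/|\lambda_2|,&\lambda_1+\lambda_2<0,\\ 2,&\lambda_1+\lambda_2\geq0.\end{cases}
$$
Ledrappier \cite{Led81} proved that one always has
\begin{equation}\label{eq upper}
\dim_H\mu\leq\dim_L\mu.
\end{equation}
The conjecture of Kaplan and Yorke \cite{KY}, in the form given by Eckmann and Ruelle \cite{ER}, predicts equality for the SRB measures of typical systems, in any dimension. Ledrappier and Young \cite{LY88} proved a version for sufficiently random compositions of diffeomorphisms. For a single diffeomorphism of a surface, no typicality is needed.

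\begin{theorem*}[\cite{Young}]
If $\mu$ is a hyperbolic SRB measure of a $C^2$ surface diffeomorphism, then $\dim_H\mu=\dim_L\mu$.
\end{theorem*}

A non-invertible map lays different parts of the attractor on top of each other, and dimension can be lost in the overlaps. Alexander and Yorke \cite{AY} showed that this happens for some fat baker's transformations, whose natural measures are Bernoulli convolutions in the stable direction. Non-invertibility also allows $\lambda_1+\lambda_2>0$, and then one expects $\mu$ to be absolutely continuous with respect to area. Tsujii confirmed this for generic solenoidal skew products \cite{Tsu01} (see also \cite{AGT}), and for generic partially hyperbolic endomorphisms of $\TT^2$ \cite{Tsu05}. His proofs use an invariant cone field and uniform transversality estimates. For local diffeomorphisms, Shu \cite{Shu09,Shu10} expressed the dimension of a hyperbolic measure through its entropy, its exponents and its folding entropy. The folding entropy measures the overlaps, and those results leave it undetermined.

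\vspace{2mm}
We say that an SRB measure $\mu$ has the \textit{Kaplan--Yorke property} if
\begin{enumerate}
\item $\dim_H\mu=\dim_L\mu$, and
\item $\mu$ is absolutely continuous with respect to area whenever $\lambda_1+\lambda_2>0$.
\end{enumerate}
Spaces of smooth maps carry the $C^\infty$ topology.

\subsection{SRB measures of typical maps}

Our main result settles the conjecture for smooth surface maps.

\begin{theorem}\label{thm generic}
There is a residual set $\mathcal R\subset C^\infty(M,M)$ such that every SRB measure of every $f\in\mathcal R$ has the Kaplan--Yorke property. Moreover, for each $n\geq1$ there is a residual set of families in $C^\infty([0,1]^n\times M,M)$ all of whose members belong to $\mathcal R$.
\end{theorem}

\begin{remark}
Non-uniformly hyperbolic SRB measures are often found on nowhere dense sets of parameters, which a residual set of maps could miss. The second statement covers them, since no parameter is excluded.
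\end{remark}

The unstable curve through a point depends on the choice of a negative orbit. An Anosov map is called \textit{special} if its unstable direction does not depend on this choice. By analogy, we call an SRB measure with $\lambda_2\leq0$ \textit{special} if, for every $k$, the $k$-jet of the unstable curve at a point is almost surely a function of that point alone. Theorem \ref{thm generic} rests on the following dichotomy, which has no genericity assumption.

\begin{theorem}\label{thm dichotomy}
Let $f\in C^\infty(M,M)$ and let $\mu$ be an SRB measure with $\lambda_2\leq0$. If $\mu$ is not special, then it is absolutely continuous with respect to area.
\end{theorem}

\begin{remark}
This is a measure-theoretic counterpart of a dichotomy of Gu and Shi \cite{GS}. They show that a toral Anosov map with one-dimensional stable bundle is either special or $u$-accessible. In the second case the unstable leaves of different negative orbits cross, and they use these crossings to prove that a topological conjugacy is smooth in the \emph{stable} direction. Theorem \ref{thm dichotomy} shows a similar effect for a measure: regularity along crossing unstable curves forces regularity across them. A measure only sees typical negative orbits, so we cannot follow accessibility paths. Our proof uses a projection estimate for families of curves.
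\end{remark}

\begin{remark}
Related alternatives for invariant directions were proved by Brown and Rodriguez Hertz \cite{BRH} for random surface diffeomorphisms, and by Cantarino and Santiago \cite{CS} for partially hyperbolic expanding maps. Brown, Lee, Obata and Ruan \cite{BLOR} adapted Tsujii's method to stationary measures. Playing a projection theorem against the dynamics goes back to Ledrappier \cite{Led92}, who used Marstrand's theorem. Our projection estimate is a variant of the restricted projection theorem of Gan, Guo and Wang \cite{GGW}. Like theirs, it relies on the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG}. Closely related estimates for plane curves appear in \cite{Wolff,Zahl,CGY}.
\end{remark}

\subsection{SRB measures of analytic maps}

For two classical families, genericity can be replaced with an explicit condition.

\begin{theorem}\label{thm anosov}
Let $f:\TT^2\to\TT^2$ be a real-analytic Anosov map with one-dimensional stable bundle. If $f$ is not special, then its SRB measure has the Kaplan--Yorke property.
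\end{theorem}

If such a map is non-invertible and special, then all its periodic points have the same stable exponent, by a theorem of An, Gan, Gu and Shi \cite{AGGS}. This gives the following corollary.

\begin{corollary}
Let $f:\TT^2\to\TT^2$ be a real-analytic Anosov map with one-dimensional stable bundle and $|\det Df|>1$. If two periodic points have different stable Lyapunov exponents, then the SRB measure of $f$ is absolutely continuous.
\end{corollary}

\begin{theorem}\label{thm solenoid}
Let $b\geq2$ be an integer, $0<\gamma<1$ and $\phi:\TT\to\RR$ real-analytic. Consider
$$f(x,y)=\big(bx,\ \gamma y+\phi(x)\big),\qquad (x,y)\in\TT\times\RR.$$
Either the attractor of $f$ is the graph of an analytic function, or its SRB measure has the Kaplan--Yorke property. In the second case this measure is absolutely continuous whenever $b\gamma>1$.
\end{theorem}

\begin{remark}
The dimension statement in Theorem \ref{thm solenoid} is due to Ren \cite{Ren}, following Ren and Shen \cite{RS}. The new part is absolute continuity. It was known for generic $\phi$ \cite{Tsu01} and under transversality conditions, which Shen \cite{Shen} verified for the classical Weierstrass example.
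\end{remark}

\begin{remark}
We do not address the existence of SRB measures. When $\lambda_1+\lambda_2=0$, we obtain dimension two but do not decide absolute continuity. Special Anosov maps are not covered by Theorem \ref{thm anosov}, since their unstable curves never cross.
\end{remark}

\noindent{\bf Organization of this paper:}
Section \ref{sec pre} collects background and reduces the main theorems to Theorem \ref{thm dichotomy} and three propositions. Section \ref{sec curves} contains the projection estimate, and Section \ref{sec dichotomy} proves Theorem \ref{thm dichotomy}. Section \ref{sec dimension} treats measures without overlaps. Sections \ref{sec generic} and \ref{sec analytic} show that unstable jets determine negative orbits for typical maps and for the two analytic families. The Appendix derives the required inequality for polynomial curves from decoupling.

\section{SRB measures and unstable jets}\label{sec pre}

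\subsection{SRB measures}\label{subsec srb}

Let $M_f=\{\tx=(x_n)_{n\in\ZZ}\;|\;f(x_n)=x_{n+1}\}$ be the inverse limit space and $\sigma$ its left shift. An ergodic measure $\mu$ has a unique $\sigma$-invariant lift $\tmu$. Its exponents are finite exactly when $\log|\det Df|\in L^1(\mu)$. In that case the critical set has measure zero and $\log\|(Df)^{-1}\|\in L^1(\mu)$. Since $f$ has bounded first and second derivatives, there is $c>0$ such that $f$ is injective on the closed ball of radius
$$\rho(x)=c\,|\det D_xf|$$
about $x$.

If $\lambda_2>0$, unstable manifolds are open and an SRB measure is absolutely continuous, so it has the Kaplan--Yorke property. From now on we assume
$$\lambda_1>0\geq\lambda_2>-\infty,\qquad \chi:=-\lambda_2.$$
We use the following standard facts of Pesin theory.

\begin{proposition}[\cite{RuSh,QXZ}]\label{prop pesin}
For $\tmu$-a.e. $\tx$ the following hold.
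\begin{enumerate}
\item There is an embedded $C^\infty$ curve $W^u_{loc}(\tx)$ through $x_0$, depending measurably on $\tx$. Each of its points has a distinguished negative orbit which approaches $(x_{-n})$ exponentially. The map $f$ sends the germ of this curve to the germ of $W^u_{loc}(\sigma\tx)$. Its tangent line $E^u(\tx)$ has exponent $\lambda_1$, and $TM/E^u$ has exponent $\lambda_2$.
\item Let $v_0\in E^u(\tx)$ be a unit vector and $v_{-n}\in T_{x_{-n}}M$ its preimages. For every $\e>0$ there is $b\geq1$ such that, for $0\leq n\leq m$,
$$\|D_{x_{-m}}f^{m-n}\|\leq be^{\lambda_1(m-n)+\e m},\qquad |v_{-n}|\leq be^{-(\lambda_1-\e)n}.$$
\item Let $\e,\delta>0$. For all large $n$ and all $0\leq i\leq n$, the map $f^i$ sends $B(x_0,e^{-(\lambda_1+\e)n})$ into $B(x_i,\delta)$. Also, the branch of $f^{-i}$ taking $x_0$ to $x_{-i}$ is defined on $B(x_0,e^{-(\chi+\e)n})$ and sends it into $B\big(x_{-i},\min\{\delta,\rho(x_{-i})\}\big)$.
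\end{enumerate}
\end{proposition}

The third item is the usual estimate in Lyapunov charts. There $f$ and its local inverses have Lipschitz constants at most $e^{\lambda_1+\e/4}$ and $e^{\chi+\e/4}$, on balls whose radii decay arbitrarily slowly along the orbit.

The distinguished negative orbits lift $W^u_{loc}(\tx)$ to a curve in $M_f$. The measure $\mu$ is SRB if $\tmu$ is an average of measures carried by such lifted curves and absolutely continuous with respect to length on them. In particular $\mu$ has no atoms and $\dim_H\mu\geq1$. An SRB measure satisfies Pesin's formula \cite[Chapter VII]{QXZ},
\begin{equation}\label{eq pesin}
h_\mu(f)=\lambda_1.
\end{equation}

\begin{lemma}\label{lem pure}
If $\mu(Z)>0$, then $\dim_HZ\geq\dim_H\mu$. Moreover, $\mu$ is either absolutely continuous or singular.
\end{lemma}

\begin{proof}
We may take $Z$ compact. The set $\bigcup_{n\geq0}f^n(Z)$ has full measure by ergodicity. Since $f$ is Lipschitz, this set has the same dimension as $Z$, and it has zero area if $Z$ does.
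\end{proof}

By the usual relation between Hausdorff and local dimensions, the first statement gives
\begin{equation}\label{eq local}
\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r}\geq\dim_H\mu\qquad\text{for }\mu\text{-a.e. }x.
\end{equation}

\subsection{Unstable jets}

For $k\geq1$, let $J^k\to M$ be the bundle of $k$-jets of unparametrized regular curves. A jet is described, up to orientation, by a unit tangent vector, the geodesic curvature and the first $k-2$ derivatives of the curvature. So the fiber $J^k_x$ is the quotient of $S^1\times\RR^{k-1}$ by an isometric involution, and we give it the quotient metric.

A germ of diffeomorphism $g$ acts on jets. In these coordinates the action is polynomial in the jet, in the derivatives of $g$ up to order $k$, and in $|Dg(v)|^{-1}$, where $v$ is the unit tangent vector. Hence, on a compact set $\mathcal K\subset J^k$, its Lipschitz constant along the fiber over $x$ is at most
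\begin{equation}\label{eq lip}
C_{\mathcal K}\Big(1+\|(D_xg)^{-1}\|+\max_{1\leq i\leq k}\|D^i_xg\|\Big)^{C_k}.
\end{equation}

Let $j^k(\tx)\in J^k_{x_0}$ be the jet of $W^u_{loc}(\tx)$ at $x_0$.

\begin{definition}
The measure $\mu$ is \textit{special} if, for every $k$, the jet $j^k(\tx)$ agrees $\tmu$-a.e. with a measurable function of $x_0$. It is \textit{invertible} if $x_{-1}$ agrees $\tmu$-a.e. with a measurable function of $x_0$.
\end{definition}

\subsection{Reduction of the main theorems}

The following three propositions are proved in Sections \ref{sec dimension}, \ref{sec generic} and \ref{sec analytic}.

\begin{proposition}\label{prop dimension}
If an SRB measure $\mu$ is invertible, then $\chi>0$ and $\dim_H\mu\geq1+\lambda_1/\chi$.
\end{proposition}

\begin{proposition}\label{prop generic}
There is a set $\mathcal R\subset C^\infty(M,M)$, with the two genericity properties in Theorem \ref{thm generic}, such that every special SRB measure of every $f\in\mathcal R$ is invertible.
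\end{proposition}

\begin{proposition}\label{prop analytic}
Let $f$ be a non-special map as in Theorem \ref{thm anosov}, or a map as in Theorem \ref{thm solenoid} whose attractor is not an analytic graph. Then two distinct orbits in the attractor with the same zeroth coordinate have different unstable $k$-jets for some $k$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm generic}, \ref{thm anosov} and \ref{thm solenoid}]
For Theorem \ref{thm solenoid}, we modify $f$ outside a compact trapping annulus and regard it as a smooth map of $\TT^2$.

If $\mu$ is absolutely continuous, then $\dim_H\mu=2$, and \eqref{eq upper} gives $\dim_L\mu=2$. Otherwise $\mu$ is special by Theorem \ref{thm dichotomy}, hence invertible by Proposition \ref{prop generic} or \ref{prop analytic}. Proposition \ref{prop dimension} gives
$$2\geq\dim_H\mu\geq1+\lambda_1/\chi.$$
Thus $\lambda_1+\lambda_2\leq0$ and $\dim_H\mu\geq\dim_L\mu$. Together with \eqref{eq upper}, this is the Kaplan--Yorke property.
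\end{proof}

\section{Measures carried by smooth curves}\label{sec curves}

This section involves no dynamics. We show that, for a measure spread along smooth curves, forgetting the jets loses no dimension until the plane is filled.

\begin{theorem}\label{thm curves}
Let $(\mathcal A,\nu)$ be a probability space and $(S_a)_{a\in\mathcal A}$ a measurable family of functions on $[0,1]$, bounded in $C^N$ for every $N$. Let $\Omega\subset[0,1]\times\mathcal A$ have positive $\Leb\times\nu$ measure. Denote by $m$ and $\bar m$ the images of $(\Leb\times\nu)|_\Omega$ under
$$(t,a)\mapsto\big(t,S_a(t),S_a'(t),\dots,S_a^{(k)}(t)\big)\qquad\text{and}\qquad(t,a)\mapsto\big(t,S_a(t)\big),$$
where $k\geq1$. Assume that $m(B(z,r))\leq Cr^s$ for all $z$ and $r$, where $1<s\leq3$. Then there is a nonzero measure $\mu_\infty\leq\bar m$ such that
\begin{enumerate}
\item if $s>2$, then $\mu_\infty$ is absolutely continuous;
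\item if $s\leq2$, then $\mu_\infty$ vanishes on sets of Hausdorff dimension less than $s$.
\end{enumerate}
\end{theorem}

For $c=(c_0,\dots,c_N)\in\RR^{N+1}$, write $P_c(t)=\sum c_it^i$. We need the following inequality, which is proved in the Appendix.

\begin{proposition}\label{prop poly}
Let $N\geq1$, $p=N(N+1)$, $\e>0$ and $R\geq1$. Let $g\in L^p([0,1]\times\RR)$ have Fourier transform in the second variable supported in $\{R\leq|r|\leq4R\}$. For every finite measure $\theta$ supported in a fixed bounded subset of $\RR^{N+1}$,
$$\int\Big|\int_0^1g\big(t,P_c(t)\big)\,dt\Big|^p d\theta(c)\leq CR^{1+\e}\,\sup_c\theta\big(B(c,R^{-1})\big)\,\|g\|_p^p.$$
The constant depends only on $N$, $\e$ and the bounded set.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm curves}]
We first approximate $\Omega$ by unions of whole arcs. Let $\Omega_a=\{t\;|\;(t,a)\in\Omega\}$ and fix $j_0\geq1$. For a dyadic interval $I$ of length $2^{-j}$ with $j\geq j_0$, put
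$$\mathcal A_I=\big\{a\;\big|\;|\Omega_a\cap I'|\geq|I'|/2\ \text{ for every dyadic }I'\supset I\text{ with }|I'|\leq2^{-j_0}\big\}.$$
The sets $\Omega^j=\bigcup_{|I|=2^{-j}}I\times\mathcal A_I$ decrease to a set $\Omega^\infty$. By the Lebesgue density theorem, $\Omega^\infty\subset\Omega$ up to a null set, and $\Omega^\infty$ has positive measure if $j_0$ is large. Let $\mu_j$ and $\mu_\infty$ be the images in the plane of the restrictions of $\Leb\times\nu$ to these sets. Then $0\neq\mu_\infty\leq\bar m$, and in total variation
\begin{equation}\label{eq variation}
\sum_{j\geq j_0}\|\mu_j-\mu_{j+1}\|\leq1,\qquad \|\mu_j-\mu_\infty\|\to0.
\end{equation}

Take an even Schwartz function $\varphi$ on $\RR$ with $\hat\varphi=1$ on $[-1,1]$ and $\hat\varphi=0$ outside $[-2,2]$. Put $\varphi_R(y)=R\varphi(Ry)$, and let $\Delta_R$ be convolution with $\varphi_{2R}-\varphi_R$. All convolutions in this proof are in the second variable. Since the first marginal of $\mu_j$ is absolutely continuous, $\varphi_R*\mu_j$ is a function.

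Fix $s'<s$ and put $\e=(s-s')/2$. Choose an integer $L\geq k$ with $3k/L\leq\e$, and set
$$N=10L,\qquad p=N(N+1),\qquad q=\frac p{p-1},\qquad R_j=2^{Lj}.$$

\begin{claim}\label{claim scale}
For $j\geq j_0$ and $1\leq R\leq R_{j+1}$, one has $\|\Delta_R\mu_j\|_q\leq C\big(R_j^{\e}R^{2-s+\e}\big)^{1/p}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim scale}]
Let $\ell=2^{-j}$. Then $\ell^{-3k}\leq R_j^\e$, and $\ell^{N+1}\leq R^{-5}$ because $R\leq\ell^{-2L}$. For a dyadic interval $I=[t_0,t_0+\ell]$, let $c(a)$ be the coefficient vector of the degree $N$ Taylor polynomial of $\tau\mapsto S_a(t_0+\ell\tau)$ at $0$. These vectors are uniformly bounded. Let $\theta_I$ be the image of $\nu|_{\mathcal A_I}$ under $a\mapsto c(a)$.

Let $\mathcal B\subset\mathcal A_I$ be the set of $a$ for which $c(a)$ lies in a given ball of radius $R^{-1}$. On $I$, the $k$-jets of any two functions $S_a$ with $a\in\mathcal B$ differ by at most $r:=C\ell^{-k}R^{-1}$. If $r\leq1$, all these jets lie in $C/r$ balls of radius $2r$. Therefore
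$$\tfrac12\ell\,\nu(\mathcal B)\leq(\Leb\times\nu)\big(\Omega\cap(I\times\mathcal B)\big)\leq Cr^{s-1}.$$
The same bound is trivial if $r>1$. Since $1+k(s-1)\leq3k$, we get
\begin{equation}\label{eq theta}
\sup_c\theta_I\big(B(c,R^{-1})\big)\leq CR_j^\e R^{1-s}.
\end{equation}

For a test function $g$,
$$\int g\,\Delta_R\mu_j=\sum_{|I|=\ell}\ell\int_{\mathcal A_I}\int_0^1\Delta_Rg\big(t_0+\ell\tau,\,S_a(t_0+\ell\tau)\big)\,d\tau\,d\nu(a).$$
We have $\|\partial_y\Delta_Rg(t,\cdot)\|_\infty\leq CR^2\|g(t,\cdot)\|_p$. So replacing $S_a(t_0+\ell\tau)$ with $P_{c(a)}(\tau)$ changes the sum by at most $CR^{-3}\|g\|_p$, which is within the claimed bound. After this replacement, H\"older's inequality, Proposition \ref{prop poly} and \eqref{eq theta} bound the term of $I$ by
$$C\big(R_j^\e R^{2-s+\e}\big)^{1/p}\,\ell^{1-1/p}\,\|g\|_{L^p(I\times\RR)}.$$
Finally $\sum_I\ell^{1-1/p}\|g\|_{L^p(I\times\RR)}\leq\|g\|_p$, and the claim follows by duality.
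\end{proof}

Suppose $s>2$, and take $s'>2$. The functions $u_j=\varphi_{R_j}*\mu_j$ satisfy
$$u_{j+1}-u_j=\sum_{R_j\leq R<R_{j+1}}\Delta_R\mu_j+\varphi_{R_{j+1}}*(\mu_{j+1}-\mu_j),$$
where $R$ runs over powers of two. By the claim, the terms of the sum have $L^q$ norms at most $CR^{(2-s')/p}$, which is summable over all $R$. By \eqref{eq variation}, the last terms are summable in $L^1$. Hence $u_j$ converges in $L^1_{loc}$. It converges to $\mu_\infty$ as a distribution, so $\mu_\infty$ is absolutely continuous.

Suppose $s\leq2$. Let $R$ be a power of two with $R_j\leq R\leq R_{j+1}$. Sum the claim over the smaller powers of two, and use $\|\varphi_1*\mu_j\|_q\leq C$. This gives
$$\|\varphi_R*\mu_j\|_q\leq CR^{(2-s')/p}.$$
Take a Schwartz function $\psi\geq0$ with $\psi\geq1$ on $[-1,1]$ and $\hat\psi$ supported in $[-1,1]$. As $\psi_R=\psi_R*\varphi_R$, the same bound holds for $\psi_R*\mu_j$. If $Y$ is a union of $n$ dyadic squares of side $R^{-1}$, then
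$$\mu_\infty(Y)\leq\mu_j(Y)\leq\int_Y\psi_R*\mu_j\leq C(nR^{-2})^{1/p}R^{(2-s')/p}=C(nR^{-s'})^{1/p}.$$
Now let $\dim_HZ<s''<s'$. For arbitrarily large $R_*$, we can cover $Z$ by dyadic squares of sides $R^{-1}\leq R_*^{-1}$, using at most $R^{s''}$ squares of each side $R^{-1}$. Thus
$$\mu_\infty(Z)\leq C\sum_{R\geq R_*}R^{(s''-s')/p},$$
which tends to zero as $R_*\to\infty$. The measure $\mu_\infty$ does not depend on $s'$, so the second item follows.
\end{proof}

\section{A non-special SRB measure is absolutely continuous}\label{sec dichotomy}

In this section we prove Theorem \ref{thm dichotomy}. Fix $k$ such that $j:=j^k$ is not a function of $x_0$. Let $\PP_x$ be the conditional measure of $\tmu$ given $x_0=x$. The first step shows that any dependence of the jet on the negative orbit repeats at all scales.

\begin{lemma}\label{lem spread}
There are a set $\Gamma\subset M_f$ with $\tmu(\Gamma)>0$ and constants $C>0$, $0<\alpha\leq1$ such that $j(\Gamma)$ is relatively compact and
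$$\PP_x\big(\Gamma\cap\{d(j,z)\leq t\}\big)\leq Ct^\alpha$$
for $\mu$-a.e. $x$, all $z\in J^k_x$ and all $t>0$.
\end{lemma}

\begin{proof}
Let $\mathcal F_n$ be the $\sigma$-algebra generated by $x_{-n}$. These $\sigma$-algebras increase to the Borel $\sigma$-algebra of $M_f$. By invariance, the law of $\sigma^{-n}\tx$ given $\mathcal F_n$ is $\PP_{x_{-n}}$. This remains true under $\PP_x$ for $\mu$-a.e. $x$.

For a positive measure set of $x$, the law of $j$ under $\PP_x$ has at least two points in its support. So there are $r,c>0$ and a set $G_0$ with $\mu(G_0)>0$ such that
$$\PP_x\big(d(j,z)>3r\big)\geq2c,\qquad\forall x\in G_0,\ \forall z\in J^k_x.$$
Given $\e>0$, choose $L\geq1$ and an $\mathcal F_L$-measurable function $j_L(\tx)\in J^k_{x_0}$ such that the set $E=\{d(j,j_L)>r\}$ has measure less than $\e$. Let $G=\{x\in G_0\;|\;\PP_x(E)\leq c\}$. Then $\mu(G)\geq\mu(G_0)-\e/c$, and
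\begin{equation}\label{eq miss}
\PP_x\big(d(j_L,z)>2r\big)\geq c,\qquad\forall x\in G,\ \forall z\in J^k_x.
\end{equation}
Fix $\e$ so small that $u(\tx)=c\,{\bf1}_G(x_0)-{\bf1}_E(\tx)$ has positive integral. Birkhoff's theorem for $\sigma^{-L}$ gives a set $\Gamma$ of positive measure, $\beta>0$ and $n_0$ such that
\begin{equation}\label{eq birkhoff}
\sum_{i=0}^{n-1}u(\sigma^{-iL}\tx)\geq\beta n,\qquad\forall\tx\in\Gamma,\ \forall n\geq n_0.
\end{equation}

Let $g_n$ be the germ of $f^{-n}$ taking $x_0$ to $x_{-n}$. Since $\log\|(Df)^{-1}\|$ is integrable, the derivatives of $g_n$ up to order $k$ grow at most exponentially in $n$, almost surely. After shrinking $\Gamma$, we may assume that $j(\Gamma)$ lies in a compact set $\mathcal K$. By \eqref{eq lip}, we may also assume that for some $\Lambda>0$, all $\tx\in\Gamma$ and all $n\geq0$, the germ $g_n$ is $e^{\Lambda(n+1)}$-Lipschitz on $\mathcal K\cap J^k_{x_0}$.

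Fix $x$ and $z\in\mathcal K\cap J^k_x$, and work under $\PP_x$. The jet $z_i=g_{iL}(z)$ is $\mathcal F_{iL}$-measurable. Let $Y_i$ be the indicator of the event
$$d\big(j_L(\sigma^{-iL}\tx),z_i\big)>2r.$$
It is $\mathcal F_{(i+1)L}$-measurable, and \eqref{eq miss} gives $\mathbb E(Y_i\,|\,\mathcal F_{iL})\geq c\,{\bf1}_G(x_{-iL})$.

Suppose that $\tx\in\Gamma$, $n\geq n_0$ and $d(j(\tx),z)\leq re^{-\Lambda Ln}$. Then $d(j(\sigma^{-iL}\tx),z_i)\leq r$ for $i<n$, and hence $Y_i\leq{\bf1}_E(\sigma^{-iL}\tx)$. By \eqref{eq birkhoff},
$$\sum_{i=0}^{n-1}\big(\mathbb E(Y_i\,|\,\mathcal F_{iL})-Y_i\big)\geq\beta n.$$
The left side is a martingale with increments bounded by one. By Azuma's inequality, this event has probability at most $e^{-\beta^2n/2}$. This proves the estimate for $z\in\mathcal K$, with $\alpha=\min\{1,\beta^2/(2\Lambda L)\}$. Any ball meeting $\mathcal K$ lies in a ball of twice the radius centered in $\mathcal K$, so the general case follows.
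\end{proof}

\begin{proof}[Proof of Theorem \ref{thm dichotomy}]
Let $D=\dim_H\mu\in[1,2]$ and $s=D+\alpha/2$. By \eqref{eq local}, we can shrink $\Gamma$ so that $\mu(B(x_0,r))\leq Cr^{D-\alpha/2}$ for all $\tx\in\Gamma$ and $r>0$. Integrating Lemma \ref{lem spread} over balls of $M$ gives
\begin{equation}\label{eq frostman}
j_*(\tmu|_\Gamma)(B)\leq Cr^s\qquad\text{for every ball }B\subset J^k\text{ of radius }r.
\end{equation}

By the SRB property, $\tmu$ is an average of absolutely continuous measures on lifted unstable curves. Fix countably many charts $(t,y)$ such that every embedded smooth curve is covered by arcs which are graphs over $0\leq t\leq1$ in these charts. Cut the unstable curves into countably many such arcs. For one of the charts, we obtain a measurable family of graphs $S_a$, a probability measure $\nu$ and a set $\Omega$ of positive $\Leb\times\nu$ measure with the following property. For $(t,a)\in\Omega$, the corresponding orbit belongs to $\Gamma$, and the density along the arc is at least a fixed constant $c>0$.

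After discarding an arbitrarily small set of $a$, the family $(S_a)$ is bounded in $C^N$ for every $N$. The functions $t,y,y',\dots,y^{(k)}$ are smooth coordinates on $J^k$ near the jets of these graphs. In the notation of Theorem \ref{thm curves}, we have $c\,m\leq j_*(\tmu|_\Gamma)$ and $c\,\bar m\leq\mu$. By \eqref{eq frostman}, that theorem applies and gives $\mu_\infty\neq0$ with $c\,\mu_\infty\leq\mu$.

The measure $\mu$ is carried by a set of dimension less than $s$, so the case $s\leq2$ is impossible. Hence $s>2$ and $\mu_\infty$ is absolutely continuous. By Lemma \ref{lem pure}, so is $\mu$.
\end{proof}

\section{The dimension of an invertible SRB measure}\label{sec dimension}

In this section we prove Proposition \ref{prop dimension}. We follow Young's argument \cite{Young}, with an additional counting step because the inverse of $f$ is only measurable. For hyperbolic measures of local diffeomorphisms, the result also follows from \cite{Shu09,Shu10}.

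\begin{proof}[Proof of Proposition \ref{prop dimension}]
On an invariant set of full measure, $f$ has a measurable inverse $T$. Fix a small $\e>0$. Since $\log\rho\in L^1(\mu)$, Ma\~n\'e's lemma \cite{Mane} gives a countable partition $\mathcal P$ of finite entropy with ${\rm diam}\,\mathcal P(x)\leq\rho(x)$ a.e. By \eqref{eq pesin}, after refining it we have $h_\mu(f,\mathcal P)>\lambda_1-\e$.

Let $(U,\kappa)$ be either $(f,\lambda_1)$ or $(T,\chi)$. The \textit{$(U,n)$-name} of $x$ is the word $\big(\mathcal P(Ux),\dots,\mathcal P(U^nx)\big)$.

\begin{claim}\label{claim names}
There is a set $X$ with $\mu(X)>3/4$ such that, for all large $n$, the points of any subset of $X$ of diameter less than $e^{-(\kappa+\e)n}$ have at most $e^{\e n}$ different $(U,n)$-names.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim names}]
Given $0<\beta<1$, Lusin's theorem gives a compact set $Q$ with $\mu(Q)>1-\beta$ and $\delta>0$ such that $\mathcal P(Uy)=\mathcal P(Uy')$ whenever $y,y'\in Q$ and $d(y,y')<\delta$. Since $\mathcal P$ has finite entropy, we can fix $\beta$ so small that
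$$v(y)=-\log(1-\beta)-{\bf1}_{M\setminus Q}(y)\log\big(\beta\,\mu(\mathcal P(Uy))\big)$$
has integral less than $\e$. For a.e. $x$ and all large $n$, the following hold:
\begin{enumerate}
\item[(a)] $\sum_{i<n}v(U^ix)\leq\e n$;
\item[(b)] if $d(x,x')<e^{-(\kappa+\e)n}$, $0\leq i\leq n$, and $x,x'$ have the same $(U,i)$-name, then $d(U^ix,U^ix')<\delta$.
\end{enumerate}
Item (a) is Birkhoff's theorem. For $U=f$, item (b) is Proposition \ref{prop pesin}(3). For $U=T$, let $g_l$ be the branch of $f^{-l}$ taking $x$ to $T^lx$. For $1\leq l\leq i$, both $T^lx'$ and $g_l(x')$ lie within $\rho(T^lx)$ of $T^lx$, where $f$ is injective. By induction on $l$ they are equal, so (b) follows from the same proposition. By Egorov's theorem, (a) and (b) hold for all $n\geq n_0$ on a set $X$ of measure greater than $3/4$.

Let $B\subset X$ have diameter less than $e^{-(\kappa+\e)n}$. Consider a word $w$ of length $i<n$. By (b), all $x\in B$ with $(U,i)$-name $w$ and $U^ix\in Q$ have the same next letter. If there is such a point, call this letter \textit{predicted} after $w$. After $w$, give the predicted letter the weight $1-\beta$, and give every other letter $A\in\mathcal P$ the weight $\beta\mu(A)$.

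Define the weight of a word as the product of the weights of its successive letters. The words of length $n$ have total weight at most one. By (a), the name of each $x\in B$ has weight at least $e^{-\e n}$. This proves the claim.
\end{proof}

For small $r>0$, put
$$n=\Big\lfloor\frac{|\log r|}{\chi+\e}\Big\rfloor,\qquad n'=\Big\lfloor\frac{|\log r|}{\lambda_1+\e}\Big\rfloor,\qquad\mathcal P_r=\bigvee_{i=-n}^{n'}f^{-i}\mathcal P.$$
The two-sided Shannon--McMillan--Breiman theorem gives $\mu(\mathcal P_r(x))\leq e^{-(\lambda_1-2\e)(n+n')}$ for a.e. $x$ and all small $r$. Choose a positive measure set $X'$ on which this holds uniformly. We take it inside one atom of $\mathcal P$ and inside both sets given by the claim.

A subset of $X'$ of diameter less than $r$ meets at most $e^{\e(n+n')}$ atoms of $\mathcal P_r$. Its measure is therefore at most $Cr^{D_\e}$, where
$$D_\e=(\lambda_1-3\e)\Big(\frac1{\chi+\e}+\frac1{\lambda_1+\e}\Big).$$
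The mass distribution principle gives $2\geq\dim_H\mu\geq D_\e$. Letting $\e\to0$ proves both assertions.
\end{proof}

\section{Unstable jets of typical maps}\label{sec generic}

In this section we prove Proposition \ref{prop generic}. A high derivative of an unstable curve is governed by the most recent part of the negative orbit. We separate two negative orbits by inserting a fast oscillation at a place which only one of them has recently visited.

Embed $M$ in some $\RR^d$ and use the induced metric. Let $\pi_M$ be the nearest point retraction of a tubular neighborhood, and extend each map $f$ to $F=f\circ\pi_M$.

A \textit{past} of $f$ is a sequence of vectors $v_{-n}\in T_{x_{-n}}M$, $n\geq0$, with $Df(v_{-n-1})=v_{-n}$ and $|v_0|=1$. For $\lambda>0$ and $b\geq1$, put $\e=\lambda/100$. We call the past \textit{$(\lambda,b)$-regular} if
\begin{equation}\label{eq regular}
\|D_{x_{-m}}f^{m-n}\|\leq be^{\lambda(m-n)+\e m},\qquad|v_{-n}|\leq be^{-(\lambda-\e)n},\qquad\forall\,0\leq n\leq m.
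\end{equation}
By Proposition \ref{prop pesin}(2), almost every orbit of an SRB measure gives a $(\lambda,b)$-regular past with $\lambda$ rational and $b\in\NN$. The number $\lambda$ can be chosen to depend only on the measure.

We attach a formal curve to a regular past. For $k\geq2$, the chain rule reads
$$(F\circ c)^{(k)}=DF\,c^{(k)}+\Phi^k,$$
where $\Phi^k$ is a sum of terms $D^iF(c^{(k_1)},\dots,c^{(k_i)})$ with $i\geq2$ and $k_1+\dots+k_i=k$. Set $w^1_n=v_{-n}$ and define inductively
\begin{equation}\label{eq series}
w^k_n=\sum_{m>n}D_{x_{-m+1}}F^{m-1-n}\big(\Phi^k_m\big).
\end{equation}
Here $\Phi^k_m$ is $\Phi^k$ evaluated at $x_{-m}$, with $w^l_m$ in place of $c^{(l)}$.

\begin{lemma}\label{lem formal}
The series \eqref{eq series} converge, and
\begin{equation}\label{eq decay}
|w^k_n|\leq Ce^{-(k\lambda-(2k-1)\e)n},
\end{equation}
where $C$ depends only on $k$, $\lambda$, $b$ and a bound for $\|F\|_{C^k}$. For almost every orbit $\tx$ of an SRB measure, the formal curve $c_0(t)=x_0+\sum_kw^k_0t^k/k!$ has the jets $j^k(\tx)$.
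\end{lemma}

\begin{proof}
Each term of $\Phi^k_m$ has at least two vector arguments. By induction,
$$|\Phi^k_m|\leq Ce^{-(k\lambda-(2k-2)\e)m}.$$
Since $(k-1)\lambda>(2k-1)\e$, the bound \eqref{eq regular} makes \eqref{eq series} geometrically convergent and gives \eqref{eq decay}.

The formal curves $c_n(t)=x_{-n}+\sum_kw^k_nt^k/k!$ satisfy $F\circ c_{n+1}=c_n$, so they lie in $M$. The series do not involve $\lambda$ or $b$, and rescaling the vectors $v_{-n}$ only rescales $t$. Hence we get a measurable invariant family of jets of curves tangent to $E^u$.

Suppose this family agrees a.e. with the unstable jets up to order $k-1$, where $k\geq2$. The difference at order $k$ is a measurable invariant section of the line bundle ${\rm Hom}\big((E^u)^{\otimes k},TM/E^u\big)$. This bundle has exponent $\lambda_2-k\lambda_1<0$, so the section vanishes by Poincar\'e recurrence.
\end{proof}

We now define countably many exceptional sets. Choose a rational $\lambda>0$, an integer $b\geq1$, an open ball $V\subset\RR^d$ with rational center and radius, and vectors $\xi,\eta$ from a countable dense set of unit vectors. Put $a=(2be^{2\lambda})^{-1}$, so that $|v_{-1}|\geq2a$ for every $(\lambda,b)$-regular past. Fix $L=L(\lambda,b)\geq1$ with
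\begin{equation}\label{eq L}
\sum_{m>L}b^2e^{-\lambda m/2}\leq a/10.
\end{equation}
Let $\mathcal E=\mathcal E(\lambda,b,V,\xi,\eta)$ be the set of maps having two $(\lambda,b)$-regular pasts $(x_{-n},v_{-n})$ and $(\bar x_{-n},\bar v_{-n})$ such that
\begin{enumerate}
\item[(i)] $x_0=\bar x_0$, $v_0=\bar v_0$, and the formal curves $c_0,\bar c_0$ have the same unparametrized jets of all orders;
\item[(ii)] $x_{-1}\in\overline V$, while $x_{-m}$ for $2\leq m\leq L$ and $\bar x_{-m}$ for $1\leq m\leq L$ lie outside the concentric open ball $2V$;
\item[(iii)] $|\langle v_{-1},\xi\rangle|\geq a$ and $|\langle{\bf n},\eta\rangle|\geq1/2$, where ${\bf n}\in T_{x_0}M$ is a unit vector orthogonal to $v_0$.
\end{enumerate}
The set $\mathcal E$ is closed. Indeed, regular pasts of a convergent sequence of maps have coordinatewise convergent subsequences, and the series \eqref{eq series} converge uniformly along the sequence.

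Take a smooth function $0\leq\psi\leq1$ supported in $2V$ and equal to one on $\overline V$. For $k\geq3$ and large $K$, define
\begin{equation}\label{eq perturb}
f_K(y)=\pi_M\Big(f(y)+K^{\frac12-k}\,\psi(y)\sin\big(K\langle y,\xi\rangle\big)\,\eta\Big).
\end{equation}

\begin{lemma}\label{lem escape}
For all large $K$, one has $f_K\notin\mathcal E$. The threshold is uniform for $f$ in a bounded subset of $C^{k+1}$.
\end{lemma}

\begin{proof}
Assume that $f_K$ has two pasts satisfying (i)--(iii). The implied constants below do not depend on $K$, on the pasts, or on $f$ in the bounded set.

The map $F_K=f_K\circ\pi_M$ has $C^{k-1}$ norm $O(1)$ and $C^k$ norm $O(K^{1/2})$. For $i\in\{0,1\}$, $y\in M$ and $v\in T_yM$,
$$D^{k+i}_yF_K(v,\dots,v)=K^{i+\frac12}\psi(y)\langle v,\xi\rangle^{k+i}\sin^{(k+i)}\big(K\langle y,\xi\rangle\big)\,\eta^\top+O\big(K^i|v|^{k+i}\big),$$
where $\eta^\top$ is the orthogonal projection of $\eta$ to $T_{f_K(y)}M$.

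The constants in \eqref{eq decay} are $O(1)$ at orders less than $k$, and $O(K^{1/2})$ at order $k$. Since $k\geq3$, each term of $\Phi^{k+1}$ has at most one factor of order $k$. Thus in \eqref{eq series} for $w_0^{k+i}$, all terms other than those containing $D^{k+i}F_K(v_{-m},\dots,v_{-m})$ contribute $O(K^i)$ in total.

By (ii), the leading terms with $m\leq L$ vanish, except the term $m=1$ of the first past. By \eqref{eq regular} and \eqref{eq L}, those with $m>L$ contribute at most $K^{i+1/2}$ times
$$\sum_{m>L}be^{(\lambda+\e)m}\big(be^{-(\lambda-\e)m}\big)^{k+i}\leq\sum_{m>L}\big(b^2e^{-\lambda m/2}\big)^{k+i}\leq(a/10)^{k+i}$$
for each past. Choose $i\in\{0,1\}$ with $|\sin^{(k+i)}(K\langle x_{-1},\xi\rangle)|\geq1/2$. Then (iii) gives
\begin{equation}\label{eq differ}
\big|\langle w^{k+i}_0-\bar w^{k+i}_0,{\bf n}\rangle\big|\geq\tfrac15a^{k+i}K^{i+\frac12}-O(K^i).
\end{equation}

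On the other hand, (i) means that $\bar c_0=c_0\circ\theta$ for a formal series $\theta$ with $\theta(0)=0$ and $\theta'(0)=1$. Taking successive scalar products with $v_0$ shows that $\theta^{(l)}(0)=O(1)$ for $l<k$ and $\theta^{(k)}(0)=O(K^{1/2})$. The chain rule now gives
$$\bar w^{k+i}_0-w^{k+i}_0=\theta^{(k+i)}(0)\,v_0+O(K^i).$$
Since $v_0\perp{\bf n}$, this contradicts \eqref{eq differ} for large $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop generic}]
Let $\mathcal R$ be the complement of the union of the countably many sets $\mathcal E$. In \eqref{eq perturb}, $f_K\to f$ in $C^{k-1}$, and $k$ is arbitrary. By Lemma \ref{lem escape}, each $\mathcal E$ is nowhere dense, so $\mathcal R$ is residual.

The families in $C^\infty([0,1]^n\times M,M)$ having a member in a given $\mathcal E$ form a closed set, since $[0,1]^n$ is compact. Applying \eqref{eq perturb} to all members with the same $K$ shows that this set is nowhere dense. This proves the statement about families.

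Let $\mu$ be a special, non-invertible SRB measure of a map $f$. Since $\mu$ is ergodic and has no atoms, a.e. point is non-periodic. So there are a non-periodic point $x_0$ and two negative orbits of $x_0$ with $x_{-1}\neq\bar x_{-1}$ which have the same unstable jets of all orders. We may choose them to satisfy Lemma \ref{lem formal} and to be $(\lambda,b)$-regular for the same $\lambda,b$. This gives (i).

If $x_{-1}$ were equal to $x_{-m}$ or $\bar x_{-m}$ for some $m\geq2$, applying $f^m$ would show that $x_0$ is periodic. Hence (ii) holds for a small ball $V$. Choosing $\xi$ close to $v_{-1}/|v_{-1}|$ and $\eta$ close to $\bf n$ gives (iii). Thus $f\notin\mathcal R$.
\end{proof}

\section{Unstable jets of analytic maps}\label{sec analytic}

In this section we prove Proposition \ref{prop analytic}. In both families, the graph transform can be carried out in a complex neighborhood of uniform size. So local unstable curves are analytic and their jets depend continuously on the orbit. Two such curves with the same jets at a point have the same germ there.

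We begin with Anosov maps. The next lemma strengthens the dichotomy of \cite{GS} in the analytic case: one coincidence of unstable germs already makes the map special.

\begin{lemma}\label{lem anosov}
Let $f$ be an analytic Anosov map of $\TT^2$ with one-dimensional stable bundle. If two distinct orbits have the same zeroth coordinate and the same unstable germ, then $f$ is special.
\end{lemma}

\begin{proof}
Let $A$ be the linearization of $f$. Its inverse limit $G$ is a compact connected abelian group, and the shift $\sigma_A$ is an automorphism. By Aoki and Hiraide \cite{AH} (see also \cite[Section 2]{GS}), $A$ is hyperbolic with one contracting eigenvalue, and $(G,\sigma_A)$ is topologically conjugate to $(\TT^2_f,\sigma)$. Let $\pi:G\to\TT^2$ be the conjugacy followed by the zeroth coordinate, so that $\pi\circ\sigma_A=f\circ\pi$.

The unstable line $L^u$ of $A$ maps to $G$ by $v\mapsto(A^nv)_{n\in\ZZ}$. A conjugacy preserves local unstable sets. Hence, for small $v\in L^u$, the points $\pi(p+v)$ trace out a neighborhood of $\pi(p)$ in the unstable curve of the orbit corresponding to $p$.

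We will use twice the following fact: an infinite closed subgroup $H\subset G$ with $\sigma_AH=H$ equals $G$. To see this, note that the character group of $G$ is $\hat G=\bigcup_n(A^T)^{-n}\ZZ^2$, and the annihilator of $H$ is invariant under $(A^T)^{\pm1}$. The matrix $A$ has no rational eigenvalue, since one eigenvalue has modulus in $(0,1)$. So a nonzero annihilator contains $N\ZZ^2$ for some $N\geq1$, and hence contains $N\hat G$. This subgroup has index at most $N^2$, which would make $H$ finite.

Let $p\neq p'$ correspond to the two given orbits, and put $\kappa=p'-p$. The orbits have the same future, so $\sigma_A^n\kappa\to0$ as $n\to+\infty$. Let $Z$ be the set of $v\in L^u$ such that $p+v$ and $p'+v$ have the same image under $\pi$ and the same unstable germ. It contains $0$. It is closed by continuity of jets and analyticity.

We show that $Z$ is open. Let $v\in Z$ and let $w\in L^u$ be small. The points $\pi(p+v+w)$ and $\pi(p'+v+w)$ lie on one local unstable curve. Their $n$-th iterates are close for all $n\geq n_0$, with $n_0$ independent of $w$, because $\sigma_A^n\kappa\to0$. They are close for $0\leq n\leq n_0$ because $w$ is small. So the two points also lie on one local stable curve, and they coincide. Their unstable germs are both given by the common curve. Hence $Z=L^u$.

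By the fact above, $L^u$ is dense in $G$. Thus $\kappa$ belongs to the closed subgroup
$$H_0=\{h\in G\;|\;\pi(q+h)=\pi(q),\ \forall q\in G\}.$$
We have $\sigma_AH_0\subset H_0$. This group is infinite, since it contains the nonzero elements $\sigma_A^n\kappa\to0$. Applying the fact again, $H_1=\bigcup_{n\geq0}\sigma_A^{-n}H_0$ is dense in $G$.

For $h\in\sigma_A^{-n}H_0$, one has $f^n(\pi(q+h))=f^n(\pi(q))$ for all $q$. The covering $f^n:\TT^2\to\TT^2$ is normal and $G$ is connected. So there is a deck transformation $g$ of this covering with
$$\pi(q+h)=g(\pi(q)),\qquad\forall q\in G.$$
Consequently the closed relation $\{(q,q')\;|\;\pi(q)=\pi(q')\}$ is invariant under simultaneous translation by $H_1$, and hence by all of $G$. Translating by $L^u$ shows that all orbits with the same zeroth coordinate have the same unstable curve. Thus $f$ is special.
\end{proof}

For skew products, the corresponding alternative is known; compare \cite{GaoShen,RS,Ren}. We include a short proof.

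\begin{lemma}\label{lem solenoid}
Let $f$ be as in Theorem \ref{thm solenoid}. If two distinct orbits in the attractor have the same zeroth coordinate and the same unstable germ, then the attractor is an analytic graph.
\end{lemma}

\begin{proof}
Let $G$ be the inverse limit of $x\mapsto bx$. Its character group is $\ZZ[1/b]$, and $t\mapsto(b^nt)_n$ maps $\RR$ onto a dense subgroup. Define
$$S(p)=\sum_{n\geq1}\gamma^{n-1}\phi(p_{-n}),\qquad\text{so that}\qquad S(\sigma p)=\gamma S(p)+\phi(p_0).$$
Orbits in the attractor correspond to elements $p\in G$. The zeroth coordinate is $(p_0,S(p))$, and the unstable curve is $t\mapsto(p_0+t,S(p+t))$.

By analyticity and density of $\RR$, the hypothesis gives $\kappa\neq0$ with $\kappa_0=0$ and $S(\cdot+\kappa)=S$. The functional equation gives $\hat S(\zeta/b)=\gamma\hat S(\zeta)$ for $\zeta\notin\ZZ$. Suppose that $\hat S(\zeta)\neq0$ for some $\zeta=q/b^l\notin\ZZ$. Then all the characters $\zeta/b^n$ are trivial on $\kappa$, so $q\kappa_{-n}=0$ for $n\geq l$. Also $b^n\kappa_{-n}=0$. Thus the order of $\kappa_{-n}$ divides $b^{|q|}$, and $\kappa_{-n+|q|}=0$ for all large $n$. This contradicts $\kappa\neq0$.

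Hence $\hat S$ is supported in $\ZZ$, so $S$ depends only on $p_0$. Its graph is the attractor, and it is analytic.
\end{proof}

Lemmas \ref{lem anosov} and \ref{lem solenoid} prove Proposition \ref{prop analytic}.

\section{Appendix: Averages over polynomial curves}

We prove Proposition \ref{prop poly}. The passage from a curve to the cone over it is the iteration of Pramanik and Seeger \cite{PS}. Decoupling is used in a similar way in \cite{GGW,CGY}. We give the argument in order to have the exact inequality needed above.

\begin{theorem}[\cite{BDG}, see also \cite{GLYZ}]\label{thm decoupling}
Let $n,K\geq1$ be integers, $p\geq n(n+1)$ and $\e>0$. For $1\leq i\leq K$, let $h_i\in L^p(\RR^n)$ have Fourier support in the $C_0K^{-n}$-neighborhood of the arc
$$\big\{(\tau,\tau^2,\dots,\tau^n)\;\big|\;(i-1)/K\leq\tau\leq i/K\big\}.$$
Then
$$\Big\|\sum_ih_i\Big\|_p^p\leq C(n,p,\e,C_0)\,K^{p-1-\frac{n(n+1)}2+\e}\sum_i\|h_i\|_p^p.$$
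\end{theorem}

This is the standard $\ell^p$ form of the theorem. It follows from the $\ell^2$ inequality at $p=n(n+1)$ by H\"older's inequality and interpolation with $p=\infty$. For $n=1$, the $\ell^2$ inequality is Plancherel's theorem. By Fubini's theorem and a linear change of variables, the inequality also holds for functions on $\RR^{N+1}$ whose Fourier supports are sent into these neighborhoods by one linear surjection $\RR^{N+1}\to\RR^n$.

\begin{proof}[Proof of Proposition \ref{prop poly}]
For an interval $I\subset[0,1]$, put $G_I(c)=\int_Ig(t,P_c(t))\,dt$, and let $G=G_{[0,1]}$. Take a Schwartz function $w$ on $\RR^{N+1}$ with Fourier support in the unit ball and with $|w|\geq1$ on the given bounded set.

The function $wG$ has Fourier support in a ball of radius $CR$. So $wG=(wG)*\Psi_R$, where $\Psi_R(c)=R^{N+1}\Psi(Rc)$ for a fixed Schwartz function $\Psi$. H\"older's inequality gives $|wG|^p\leq C|wG|^p*|\Psi_R|$, and hence
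$$\int|G|^p\,d\theta\leq CR^{N+1}\sup_c\theta\big(B(c,R^{-1})\big)\,\|wG\|_p^p.$$
It therefore suffices to prove
\begin{equation}\label{eq goal}
\|wG\|_p^p\leq CR^{-N+\e}\|g\|_p^p.
\end{equation}

Fix a multiple $J$ of $N!$ with $Np/J\leq\e/2$, and put $K=\lceil R^{1/J}\rceil$. Then $R\leq K^J\leq2^JR$. A smooth partition of unity in the frequency $r$ splits $g$ into $O(K^N)$ functions. Each has $L^p$ norm $O(\|g\|_p)$ and frequencies
$$r=r_0\big(1+O(K^{-N})\big)\qquad\text{for some }r_0\text{ with }R\leq|r_0|\leq4R.$$
Summing these pieces costs a factor $CK^{Np}\leq CR^{\e/2}$ in \eqref{eq goal}. So it is enough to prove \eqref{eq goal} for one piece, with $\e/2$ in place of $\e$.

The Fourier support of $wG_I$ lies within distance one of the vectors $r(1,t,\dots,t^N)$ with $t\in I$. For $1\leq j\leq J$, put
$$n_j=\min\{N,\lfloor J/j\rfloor\}.$$
Let $I=[t_0,t_0+K^{1-j}]$ and $n=n_j$. Consider the linear surjection $\RR^{N+1}\to\RR^n$ determined by
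$$(1,t,\dots,t^N)\longmapsto r_0^{-1}(\tau,\dots,\tau^n),\qquad\tau=K^{j-1}(t-t_0).$$
Its norm is at most $CR^{-1}K^{n(j-1)}\leq CK^{-n}$, because $nj\leq J$. Divide $I$ into $K$ equal intervals $I'$. This linear map sends the Fourier support of each $wG_{I'}$ into the $CK^{-n}$-neighborhood of the corresponding arc in Theorem \ref{thm decoupling}. Hence
$$\|wG_I\|_p^p\leq CK^{p-1-\frac{n_j(n_j+1)}2+\frac\e2}\sum_{I'}\|wG_{I'}\|_p^p.$$

We apply this for $j=1,\dots,J$. Since $N!$ divides $J$,
$$\sum_{j=1}^J\frac{n_j(n_j+1)}2=\sum_{n=1}^Nn\cdot\#\{j\;|\;n_j\geq n\}=\sum_{n=1}^Nn\cdot\frac Jn=NJ.$$
Therefore
$$\|wG\|_p^p\leq CK^{J(p-1-N+\e/2)}\sum_{|I|=K^{-J}}\|wG_I\|_p^p.$$
Finally, apply H\"older's inequality in $t$ and integrate first in $c_0$. This gives
$$\|wG_I\|_p^p\leq C|I|^{p-1}\|g\|^p_{L^p(I\times\RR)}.$$
Summing over $I$, we obtain $\|wG\|_p^p\leq CR^{-N+\e/2}\|g\|_p^p$, as required.
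\end{proof}

\end{document}
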